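\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[titletoc]{appendix}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
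\DeclareMathOperator{\im}{Im}

\title{Cylindrical and Spherical Phases of Nuclear Matter in a Diffuse Interface Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nuclear matter in a neutralizing background, described by a rotation invariant three-dimensional density functional with unscreened Coulomb repulsion. For an open set of local potentials and of arbitrarily weak short range forces, we determine the ground states on an interval of densities. As the density grows, they form a hexagonal array of straight parallel cylinders, then a body-centered cubic crystal, and then uniform matter. Both transitions are of first order. No symmetry is imposed on the competitors, and the bounds are uniform in the size of the system.
\end{abstract}

\section{Introduction and Main Theorem}

In the liquid drop model for the crust of a neutron star, the nuclei occupy a set $\Omega\subset\R^3$ and the electrons form a uniform background of relative density $\vartheta$. The energy is the perimeter of $\Omega$ plus the Coulomb energy of $1_\Omega-\vartheta$; see \cite{EFK,FLS}. According to \cite{RPW,HSY}, ground states should be periodic. With increasing $\vartheta$ one should meet spheres, cylinders, slabs, cylindrical holes, spherical holes and finally uniform matter. In particular, the dimension of the periodicity should jump at certain critical densities. Neither the cylindrical (`spaghetti') phase nor the lattice of spheres has been established.

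We prove the existence of both phases, and of the transition between them, in a diffuse interface counterpart of this model. It is of Thomas--Fermi--von Weizs\"acker type, and related functionals are used in computations of nuclear pasta \cite{Oy}. Let $\Gamma\subset\R^3$ be any lattice of full rank, and write $\av{\cdot}$ for the mean of a periodic function. A $\Gamma$-periodic density $\rho\ge0$ is \emph{admissible} if $\sqrt\rho\in H^1_{\rm loc}$ and $\av\rho=\vartheta$. Its energy per unit volume is
\begin{equation}\label{eq:E}
\E_\vartheta[\rho]:=\Av{8\pi|\nabla\sqrt\rho|^2+W(\sqrt\rho)+\frac12(\rho-\vartheta)\,\big(|x|^{-1}+w\big)*(\rho-\vartheta)} .
\end{equation}
Here convolution with $|x|^{-1}$ means $4\pi(-\Delta)^{-1}$, and the factor $8\pi$ is a choice of units. The function $W$ is the equation of state, and the radial function $w$ is a short range force. We fix a sufficiently large integer $N$ and let $\mathcal X$ be the Banach space of pairs $(W,w)$ with $W\in C^N(\R)$ for which
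\[
\|W\|:=\sum_{n\le N}\sup_{s}\frac{|W^{(n)}(s)|}{(1+|s|)^4}\qquad\text{and}\qquad \|w\|:=\int_{\R^3}(1+|x|)^N|w|\,dx
\]
are finite. We denote by $E_{\vartheta,L}$ the infimum of \eqref{eq:E} for $\Gamma=L\Z^3$.

To describe the phases, let
\[
R_j:=\{(e_i-e_l)/\sqrt2:\ 1\le i\ne l\le j+1\},\qquad h_j(x):=\sum_{r\in R_j}e^{ir\cdot x},\qquad j=2,3 .
\]
We identify the span of $R_3$ with $\R^3$ in such a way that $R_2\subset\{x_3=0\}$. The function $h_2$ does not depend on $x_3$ and is maximal on a hexagonal array of lines. The function $h_3$ is maximal on a body-centered cubic (bcc) lattice. We call a density \emph{hexagonal}, respectively \emph{bcc}, if it has the same symmetry group as a dilate of $h_2$, respectively $h_3$.

\begin{theorem}[Ground States and Phase Transitions]\label{th:main}
Let $\delta_0>0$. There are an interval $[\vartheta_-,\vartheta_+]\subset(0,\infty)$ and a non-empty open set $\mathcal O\subset\mathcal X$, on which $\|w\|<\delta_0$, with the following property. For $(W,w)\in\mathcal O$ and $\vartheta\in[\vartheta_-,\vartheta_+]$ there are a hexagonal density $\rho_{2,\vartheta}$ and a bcc density $\rho_{3,\vartheta}$, both of mean $\vartheta$, such that, with
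\[
\rho_{0,\vartheta}\equiv\vartheta,\qquad e_j(\vartheta):=\E_\vartheta[\rho_{j,\vartheta}],\qquad e(\vartheta):=\min_{j=0,2,3}e_j(\vartheta),
\]
the following statements hold.
\begin{enumerate}
\item[(i)] For all large $L$ we have $E_{\vartheta,L}\le e(\vartheta)+CL^{-2}$.
\item[(ii)] There is $c=c(\vartheta,W,w)>0$ such that, for every lattice $\Gamma$ and every admissible $\rho$,
\begin{equation}\label{eq:main}
\E_\vartheta[\rho]\ge e(\vartheta)+c\,\av{\dist^2},\qquad \dist(z):=\min\big\|\sqrt\rho-\sqrt{\rho_{j,\vartheta}\circ g}\big\|_{L^2(B_1(z))}.
\end{equation}
The minimum runs over rigid motions $g$ and over those $j$ with $e_j(\vartheta)=e(\vartheta)$. Moreover, $\E_\vartheta[\rho]=e(\vartheta)$ if and only if $\rho$ is one of these $\rho_{j,\vartheta}\circ g$.
\item[(iii)] There are $\vartheta_-<\vartheta_1<\vartheta_2<\vartheta_+$ such that the only minimizing index is
\[
j=2\ \text{ for }\vartheta<\vartheta_1,\qquad j=3\ \text{ for }\vartheta_1<\vartheta<\vartheta_2,\qquad j=0\ \text{ for }\vartheta>\vartheta_2 .
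\]
The function $e$ is $C^1$ except at $\vartheta_1$ and $\vartheta_2$, where its derivative jumps.
\end{enumerate}
\end{theorem}

\begin{remark}
By (i) and (ii), $e(\vartheta)$ is the thermodynamic limit of $E_{\vartheta,L}$. In a cube that does not fit the optimal pattern, minimizers still satisfy $\av{\dist^2}\le CL^{-2}$.
\end{remark}

\begin{remark}
The set $\mathcal O$ is a neighborhood of a pair given in \eqref{eq:pair}, where $W$ is a double well potential whose wells are of order $|\eps|$ apart. The ground states have the form
\[
\sqrt{\rho_{j,\vartheta}(x)}=1-2\eps+\frac{2\eps}{j-1}\,h_j(t_jx)+O(\eps^2),\qquad t_j=1+O(\eps),\qquad j=2,3.
\]
Both signs of $\eps$ are allowed. For $\eps<0$ we obtain cylindrical holes, spherical holes and uniform matter, in the order predicted in \cite{RPW,HSY}. For $\eps>0$ we obtain rods and balls of increased density.
\end{remark}

\begin{remark}
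Since $\mathcal O$ is open, no exact relation among the parameters is needed. For instance, $w$ may be a finite linear combination of Yukawa potentials $e^{-\mu|x|}/|x|$. Such combinations are dense, by the Hahn--Banach theorem and the injectivity of the Laplace transform.
\end{remark}

\begin{remark}
Theorem \ref{th:main} does not settle the conjecture for the liquid drop functional itself. Our $W$ and $w$ come from a particular open set, the density modulations are weak, and the slab phase is not treated. We do not know whether one can take $w=0$.
\end{remark}

For the liquid drop model, Alberti, Choksi and Otto \cite{ACO} proved that the energy of minimizers is uniformly distributed. In the dilute limit, the leading term of the energy was found by Emmert, Frank and K\"onig \cite{EFK}, and the next one by Frank, Lewin and Seiringer \cite{FLS}. Chodosh and Gianocca \cite{CG} showed that the optimal isolated nucleus is a ball. The arrangement of the nuclei is governed by the jellium problem. This problem has recently been solved in the plane \cite{OA,MS}, while in three dimensions bcc is known to be optimal among lattices \cite{MN}.

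Exact periodicity of minimizers of related functionals is known for one-dimensional patterns \cite{GS,DR}; see in particular Reggiani's work \cite{Re} on isotropic Ohta--Kawasaki energies. For classical particles, three-dimensional periodic ground states were obtained by S\"ut\H{o} \cite{Su} and by Flatley and Theil \cite{FT}. We are not aware of an earlier proof, in a rotation invariant three-dimensional model, of a ground state that is constant along one direction and crystalline in the other two. Nor do we know of a proof of a transition from such a state to a fully three-dimensional crystal.

Our proof starts from a choice of $W$ for which the energy with $w=0$ is a perfect square, as in Bogomol'nyi's argument \cite{Bo}. All solutions of a semilinear elliptic equation with the right mean density are then ground states. As in \cite{Su}, we add a force with non-negative, compactly supported Fourier transform, and we let this transform vanish on four spheres. Landau's theory of weak crystallization \cite{AM,Le} suggests which patterns survive. That theory compares a few trial states, whereas we have to exclude all other states, periodic or not. This is achieved by a Liouville theorem: at small amplitude the spectrum of any surviving state is part of a root system, and only three states remain. We then show that the classification survives perturbations, uniformly in the volume. As in \cite{Th,FT}, the configuration is compared locally with rotated copies of the crystal. The cylinders have a soft twisting mode, which we control with the saddle-splay null Lagrangian from liquid crystal theory \cite{Er}.

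Section \ref{se:upper} constructs the three phases and proves parts (i) and (iii). Section \ref{se:lower} proves part (ii). It relies on the Liouville theorem and on its linearized version, which are proved in Appendices \ref{ap:nonlinear} and \ref{ap:linear}.

\paragraph{Notation.} We write $\hat f(k)=\int fe^{-ik\cdot x}\,dx$, and call the support of $\hat f$ the \emph{spectrum} of $f$. An \emph{infinitesimal motion} is an affine vector field with antisymmetric linear part. We put $x^\perp:=(-x_2,x_1,0)$ and
\[
u_0:=0,\qquad u_2:=2h_2,\qquad u_3:=h_3,\qquad q(u):=u^2-4u .
\]
The parameters $\delta$, $\eps$, $\kappa$ introduced below are chosen small in this order. In Sections \ref{se:upper} and \ref{se:lower}, constants $C$ do not depend on them, while constants $C'$ may depend on $\delta$ and $\eps$. No constant depends on $\Gamma$.

\section{Upper Bound of the Ground State Energy}\label{se:upper}

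We begin by specifying the potentials. Fix a real function $b_1\in C^\infty(\R)$ that vanishes on $[9/2,\infty)$ and has in $[0,9/2)$ exactly the zeros $2,3,4$, all simple. Define Schwartz functions $K_1$ and $K$ by
\[
\hat K_1(k)=b_1(|k|^2),\qquad K=(\Delta+1)K_1 .
\]
Thus $\hat K(k)=0$ whenever $|k|^2$ is a positive integer. Fix also a smooth function $\Pi$ that vanishes on $[-20,20]$, is positive elsewhere, and equals $u^4$ for $|u|\ge40$. For $\delta,\eta>0$ and $\eps\neq0$, put $s_0:=1-2\eps$ and
\begin{equation}\label{eq:pair}
\begin{aligned}
W(s)&=-8\pi(s-s_0)^2(s+s_0)+8\pi\eps^2\big(\Pi(u)+\eta u^4+\tilde G(u)\big),\qquad u=\frac{s-s_0}\eps,\\
w&=4\pi\big(\delta^2K*K+\tilde w\big).
\end{aligned}
\end{equation}
We fix $\delta$ with $4\pi\delta^2\|K*K\|<\delta_0/2$. The set $\mathcal O$ will consist of the pairs \eqref{eq:pair} with $\|\tilde G\|+\|\tilde w\|<\eta^2$, for suitably small $\eps$ and $\eta$.

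Write $\sqrt\rho=s_0+\eps u$ and
\[
\varrho(u):=\frac{\rho-s_0^2}{2\eps}=s_0u+\frac\eps2u^2=u+\frac\eps2q(u),\qquad m:=\frac{\vartheta-s_0^2}{2\eps},\qquad \bar\varrho:=\varrho(u)-m .
\]
Neutrality means $\av{\bar\varrho}=0$, and we let $\phi$ be a periodic solution of $-\Delta\phi=\bar\varrho$. The gradient term, the Coulomb term and the cubic part of $W$ add up to $8\pi\eps^2$ times
\[
\av{|\nabla u|^2+|\nabla\phi|^2-2u\varrho(u)}=\av{|\nabla(u-\phi)|^2}-2m\av u .
\]
Hence $\E_\vartheta[\rho]=8\pi\eps^2\F[u]$, where
\begin{equation}\label{eq:F}
\F[u]:=\Av{|\nabla(u-\phi)|^2+\delta^2|K*\bar\varrho|^2+\Pi(u)+G(u)+\bar\varrho\,\tilde w*\bar\varrho}
\end{equation}
and $G(u)=-2mu+\eta u^4+\tilde G(u)$. We regard $p:=(m,G,\tilde w)$ as an independent parameter, of size
\[
\kappa:=|m|+\|G\|+\|\tilde w\| .
\]
Let $\cS_j$ be the space of real functions invariant under all rigid motions that preserve $u_j$. Functions in $\cS_j$ are even, and $\cS_0$ consists of the constants.

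\begin{proposition}[The Three Phases]\label{pr:phases}
Let $j\in\{0,2,3\}$. If $|\eps|$ and then $\kappa$ are small enough, there are $U_j\in\cS_j$ and $t_j>0$ such that $V=V_j:=U_j(t_j\,\cdot)$ satisfies $\av{\varrho(V)}=m$ and has the following properties.
\begin{enumerate}
\item[(a)] $\|U_j-u_j\|_{C^4}+|t_j-1|\le C|\eps|$.
\item[(b)] There are $\varphi=\varphi_j$ and $\beta=\beta_j$, with the symmetries of $V$ and with $\|\varphi\|_{C^4}+\|\beta\|_{C^4}\le C'\kappa$, such that, for $\bar\varrho=\varrho(V)-m$,
\begin{equation}\label{eq:EL}
\begin{gathered}
\Delta\varphi=\Delta V+\bar\varrho,\qquad \beta=\delta K*\bar\varrho,\\
2\Delta\varphi=G'(V)+2\varrho'(V)\big(\delta K*\beta+\tilde w*\bar\varrho-\varphi\big).
\end{gathered}
\end{equation}
\item[(c)] The function $A\mapsto\F[V(A\,\cdot)]$ of $A\in\R^{3\times3}$ is $C^2$ near the identity and stationary there.
\item[(d)] The energy $F_j:=\F[V_j]$ is a $C^1$ function of $p$ and vanishes at $p=0$. If $U^0_j$ denotes $U_j$ at $p=0$, then $\av{\varrho(U^0_j)}=0$, and the differential of $F_j$ at $0$ is
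\[
p\mapsto\Av{G(U_j^0)+\varrho(U_j^0)\,\tilde w*\varrho(U_j^0)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $j=0$ we take the small constant $V$ with $\varrho(V)=m$, $\beta=0$ and $\varphi=G'(V)/(2\varrho'(V))$. Now let $j\in\{2,3\}$. We only consider functions close to $u_j$. Since $\|u_j\|_\infty=12$, the term $\Pi$ plays no role.

\textit{Step 1: States of Zero Energy.} The frequencies of a function in $\cS_j$ lie in the lattice generated by $R_j$, so their squared lengths are integers. The kernel of $\Delta+1$ on $\cS_j$ is spanned by $h_j$. Let $P$ be the orthogonal projection onto it. Each element of $R_j$ is the sum of $2(j-1)$ ordered pairs from $R_j$, so $Ph_j^2=2(j-1)h_j$. This gives
\[
Pq(u_j)=0,\qquad P\big(q'(u_j)h_j\big)=4h_j .
\]
For $\eps\ne0$, the equation $\Delta U+\varrho(U)=0$ is equivalent to
\[
(\Delta+1)U+\frac\eps2(1-P)q(U)+Pq(U)=0 .
\]
At $\eps=0$ this has the solution $u_j$, with invertible linearization $\cS_j\cap H^6\to\cS_j\cap H^4$. The implicit function theorem yields a solution $U_j^0=u_j+O(\eps)$, and $\Delta+\varrho'(U^0_j)$ is invertible on $\cS_j$ for small $\eps\neq0$. The function $\varrho(U_j^0)=-\Delta U_j^0$ has mean zero, and therefore $K*\varrho(U_j^0)=0$. Thus both squares in \eqref{eq:F} vanish at $U_j^0$ when $p=0$.

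\textit{Step 2: Continuation in $p$.} We look for a critical point of $(U,t)\mapsto\F[U(t\,\cdot)]$ on $(\cS_j\cap H^6)\times\R$ under the constraint $\av{\varrho(U)}=m$. Together with the constraint, the critical point equations define a $C^1$ map of $U$, $t$, the Lagrange multiplier and $p$, with values in $(\cS_j\cap H^4)\times\R^2$. At $p=0$ it vanishes at $(U_j^0,1,0)$. Its linearization there is Fredholm of index zero, because the principal part is $-2\Delta$.

Let $(v,\dot t,\dot\mu)$ be in the kernel. Then $\av{\varrho'(U_j^0)v}=0$, and the Hessian of $\F$ vanishes on $(v,\dot t)$. Hence the linearizations of $\nabla(u-\phi)$ and of $K*\bar\varrho$ are both zero. Since $\hat K$ has a simple zero at $|k|=1$ and $P\varrho(U_j^0)\ne0$, the second fact forces $\dot t=0$. The first then gives $\Delta v+\varrho'(U^0_j)v=0$. So $v=0$, and hence $\dot\mu=0$.

The implicit function theorem now provides $(U_j,t_j)$, depending in a $C^1$ way on $p$. This proves (a). The Euler--Lagrange equation is \eqref{eq:EL}, where $\varphi$ differs from $V-\phi$ by a constant that accounts for the multiplier. Both $\varphi$ and $\beta$ vanish at $p=0$, which gives (b). The two squares in \eqref{eq:F} are $O(\kappa^2)$, which gives (d).

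\textit{Step 3: Vanishing of the Stress.} The mean of $\varrho(V(A\,\cdot))$ does not depend on $A$, and the energy depends on $A$ only through the numbers $|A^Tk|^2$, where $k$ runs over the frequency lattice of $V$. It is therefore $C^2$, with gradient of the form $\sum_kc_k\,k\otimes k$ at the identity. By symmetry, this matrix is a multiple of the projection onto the span of $R_j$. Its trace is zero by stationarity in $t$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} (i) and (iii)]
Set $\rho_{j,\vartheta}:=(s_0+\eps V_j)^2$, so that $e_j=8\pi\eps^2F_j$. For (i), choose $A=I+O(1/L)$ such that $A^T$ maps a basis of the frequency lattice of $V_j$ into $(2\pi/L)\Z^3$. Then $V_j(A\,\cdot)$ is $L\Z^3$-periodic and neutral. By (c), its energy is $F_j+O(L^{-2})$.

For (iii), introduce the variable
\[
\tau:=\frac{\vartheta-s_0^2}{2s_0\eta}=\frac{\eps m}{s_0\eta},
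\]
and let $[\vartheta_-,\vartheta_+]$ correspond to $-100\le\tau\le0$. On this interval $\kappa\le C'\eta$ for $(W,w)\in\mathcal O$. From $\av{\varrho(U_j^0)}=0$ we obtain $-2m\av{U_j^0}=\eta\tau\av{(U_j^0)^2}$. Hence, by (d),
\[
\eta^{-1}F_j\longrightarrow\tau\av{(U_j^0)^2}+\av{(U_j^0)^4}\qquad\text{as }\eta\to0,
\]
in $C^1([-100,0])$ and uniformly on $\mathcal O$. Counting closed walks of lengths two and four gives
\[
\av{h_2^2}=6,\qquad\av{h_2^4}=90,\qquad\av{h_3^2}=12,\qquad\av{h_3^4}=540 .
\]
For $j=2,3,0$ the limits above are therefore within $O(\eps)$ of the affine functions
\[
24\tau+1440,\qquad 12\tau+540,\qquad 0 .
\]
Their minimum is attained by the first for $\tau<-75$, by the second for $-75<\tau<-45$, and by the third for $\tau>-45$. Both crossings are transversal, so this picture persists for small $\eps$ and $\eta$.
\end{proof}

\section{Lower Bound of the Ground State Energy}\label{se:lower}

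Let $\cM$ be the compact set of triples
\[
(V,\varphi,\beta)=(V_j,\varphi_j,\beta_j)\circ g,\qquad j\in\{0,2,3\},\quad g\text{ a rigid motion}.
\]
For a $\Gamma$-periodic $u\in H^1_{\rm loc}$ with $\av{\varrho(u)}=m$, define
\[
d(z):=\min_{(V,\varphi,\beta)\in\cM}\|u-V\|_{L^2(B_1(z))} .
\]
We choose a minimizer $Z^z=(V^z,\varphi^z,\beta^z)$, measurably in $z$ and compatibly with translations by $\Gamma$, and denote its index by $j(z)$. Part (ii) of the theorem will follow from the next statement.

\begin{proposition}[Lower Bound]\label{pr:lower}
If $|\eps|$ and then $\kappa>0$ are small enough, then for every $\Gamma$ and every such $u$,
\[
\F[u]\ge\av{F_{j(\cdot)}}+\av{d^2}/C' .
\]
\end{proposition}

We first show that the local references $Z^z$ vary slowly where $d$ is small.

\begin{lemma}[Comparison of references]\label{le:orbit}
Let $(V,\varphi,\beta),(V',\varphi',\beta')\in\cM$ and $s:=\|V-V'\|_{L^2(B_{1/2})}$. There is an infinitesimal motion $\xi$, with coefficients bounded by $Cs$, such that for $|\alpha|\le2$
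\[
|\partial^\alpha(V'-V)|\le Cs\,(1+|x|),\qquad|\partial^\alpha(V'-V-\xi\cdot\nabla V)|\le Cs^2(1+|x|)^2 .
\]
The same bounds hold for $\varphi$ and $\beta$, with the same $\xi$ and with $C'\kappa$ in place of $C$.
\end{lemma}

\begin{proof}
The orbit of $u_j$ is the quotient of the group of rigid motions by the stabilizer of $u_j$, a compact manifold. By analyticity, restriction to $B_{1/2}$ embeds the three orbits disjointly in $L^2(B_{1/2})$. The function $U_j$ is invariant under the same stabilizer. By Proposition \ref{pr:phases}(a), the orbits of the $V_j$ are therefore $C^1$-small perturbations of these embeddings.

Hence, if $s$ is below a universal constant, the two triples have the same index and differ by a rigid motion within distance $Cs$ of the identity. Taylor's formula gives the claim. For larger $s$ take $\xi=0$.
\end{proof}

With the weight $\omega(x):=(1+|x|)^{-8}$, put
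\[
D(z)^2:=\int|u-V^z|^2\,\omega(x-z)\,dx,\qquad P(z):=\int\Pi(u)\,\omega(x-z)\,dx .
\]
Clearly $d\le CD$. We claim that conversely
\begin{equation}\label{eq:Dd}
\av{D^2}\le C_1\av{d^2}
\end{equation}
with a universal $C_1$. If $|y-z|\le1$, then $B_1(y)\cap B_1(z)$ contains a ball of radius $1/2$, so Lemma \ref{le:orbit} gives $|V^y-V^z|\le C(d(y)+d(z))(1+|x-z|)$. Joining $z$ to $z+h$ by at most $1+|h|$ such steps, we see that the mean over $z$ of $\|u-V^z\|_{L^2(B_1(z+h))}^2$ is at most $C(1+|h|)^4\av{d^2}$. Integration against $\omega(h)$ yields \eqref{eq:Dd}.

We also record two elementary bounds. For all $y$ and $z$,
\begin{equation}\label{eq:far}
\|V^y-V^z\|_{L^2(B_1(y))}\le C\big(D(y)+D(z)\big)(1+|y-z|)^4,
\end{equation}
and, pointwise,
\begin{equation}\label{eq:quartic}
|u-V^z|^4\le C\big(|u-V^z|^2+\Pi(u)\big).
\end{equation}

Fix radial Schwartz functions $\chi$ and $\chi_1$ such that $\int\chi=1$, $\hat\chi$ is supported in $B_{1/4}$, and $\hat\chi_1=1$ on $B_2$. We measure the local orientation of $u$ by the matrix field
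\[
Q:=\chi*(\nabla\tilde u\otimes\nabla\tilde u),\qquad\tilde u:=\chi_1*u .
\]
It is constant when $u$ is a reference $V$. The saddle-splay density
\[
\cN:=\sum_{i,l,n}\big(\partial_iQ_{ln}\,\partial_lQ_{in}-\partial_iQ_{in}\,\partial_lQ_{ln}\big)
\]
satisfies $\av\cN=0$, by integration by parts.

\begin{lemma}[Local stability]\label{le:local}
There is a universal constant $C_0$ with the following property. For every $\gamma>0$ there are $r,\eps_0>0$ such that, if $|\eps|\le\eps_0$ and if
\begin{equation}\label{eq:res}
\Delta(u-V^z)+\varrho(u)-\varrho(V^z)=\dv X,\qquad\Delta K_1*\big(q(u)-q(V^z)\big)=Y
\end{equation}
holds in $B_r(z)$, then
\begin{equation}\label{eq:local}
d(z)^2+C_0\,\cN(z)\le\gamma D(z)^2+r\Big(\|X\|^2_{L^2(B_r(z))}+\|Y\|^2_{L^2(B_r(z))}+P(z)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $z=0$. We have $|\nabla Q(0)|\le C(D+D^2)$, and $D^4\le C(D^2+P)$ by \eqref{eq:quartic}. So the left side of \eqref{eq:local} is at most $C(D^2+P)$.

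Suppose that \eqref{eq:local} fails along a sequence with $r=n$ and $\eps_n\to0$. We denote the functions by $u^{(n)}$ and $V^{(n)}$. Then $D_n>0$ and
\[
\|X_n\|_{L^2(B_n)}^2+\|Y_n\|_{L^2(B_n)}^2+P_n\le CD_n^2/n .
\]
Since $D_n^2\le C(1+P_n)$, the sequence $D_n$ is bounded. The functions $v_n:=(u^{(n)}-V^{(n)})/D_n$ have norm one in $L^2(\omega)$, and $D_nv_n^2$ is bounded in $L^2(\omega)$ by \eqref{eq:quartic}. By the first equation in \eqref{eq:res}, $v_n$ is bounded in $H^1_{\rm loc}$.

Along a subsequence, $v_n\to v$ strongly in $L^2_{\rm loc}$ and weakly in $L^2(\omega)$. Moreover $V^{(n)}\to V=u_j\circ g$ in $C^2_{\rm loc}$, and $D_n$ converges. The weighted bounds allow us to pass to the limit in convolutions with Schwartz functions. Note that $(\Delta+1)V=0$ and $K_1*q(V)$ is constant.

\textit{Case 1: $\lim D_n>0$.} The limit $u$ of $u^{(n)}$ satisfies $|u|\le20$, because $P_n\to0$. It solves
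\begin{equation}\label{eq:limit}
(\Delta+1)u=0,\qquad\Delta K_1*q(u)=0 .
\end{equation}
By Proposition \ref{pr:liouville}, $u$ is a rigid motion of $u_0$, $u_2$ or $u_3$. Hence $d_n\to0$ and $\cN_n\to0$. This contradicts $d_n^2+C_0\cN_n>\gamma D_n^2$.

\textit{Case 2: $D_n\to0$.} We have
\[
\frac{q(u^{(n)})-q(V^{(n)})}{D_n}=(2V^{(n)}-4)v_n+D_nv_n^2,
\]
and the last term tends to zero in $L^1(\omega)$. So $v$ solves
\begin{equation}\label{eq:linear}
(\Delta+1)v=0,\qquad\Delta K_1*\big((V-2)v\big)=0 .
\end{equation}
After a rotation of the coordinates, Proposition \ref{pr:linear} gives $v=y\cdot\nabla V$ with $y=\xi+\sigma x_3x^\perp$. Here $\xi$ is an infinitesimal motion, and $\sigma=0$ unless $j=2$. Using $V^{(n)}\circ\exp(D_n\xi)$ as a competitor for $d_n$, we find
\[
\limsup d_n^2/D_n^2\le\sigma^2\|x_3\,x^\perp\cdot\nabla V\|^2_{L^2(B_1)}\le C\sigma^2 .
\]

Next, $\cN_n/D_n^2$ converges to the saddle-splay density of $\dot Q:=\chi*(\nabla V\otimes\nabla v+\nabla v\otimes\nabla V)$. Convolution with $\chi$ removes all non-zero frequencies of $V$ and of its products, and it preserves affine functions. Therefore
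\[
\dot Q_{il}=\sum_n\big(\partial_iy_n\,Q^0_{nl}+\partial_ly_n\,Q^0_{ni}\big),\qquad Q^0:=\av{\nabla V\otimes\nabla V}.
\]
This is constant if $\sigma=0$. If $j=2$, then $Q^0=\operatorname{diag}(12,12,0)$, and the only non-constant entries are $\dot Q_{3l}=\dot Q_{l3}=12\sigma(x^\perp)_l+\text{const}$ for $l=1,2$. In all cases $\cN_n/D_n^2\to-288\sigma^2$. If $C_0\ge C/288$, this again contradicts $d_n^2+C_0\cN_n>\gamma D_n^2$.
\end{proof}

The references are not zeros of the two squares in \eqref{eq:F}, so we recenter these squares. For all smooth $\Gamma$-periodic $\varphi$ and $\beta$,
\begin{equation}\label{eq:dual}
\F[u]=\Av{|\nabla(u-\phi-\varphi)|^2+|\delta K*\bar\varrho-\beta|^2+\Pi(u)+\cL[u,\varphi,\beta]},
\end{equation}
where
\[
\cL[u,\varphi,\beta]:=(\varphi-2u)\Delta\varphi-2\varphi\bar\varrho+2\delta\,\bar\varrho\,K*\beta-\beta^2+G(u)+\bar\varrho\,\tilde w*\bar\varrho .
\]
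We will use \eqref{eq:dual} with the glued fields
\[
\varphi^\sharp(x):=\int\chi(x-y)\varphi^y(x)\,dy,\qquad\beta^\sharp(x):=\int\chi(x-y)\beta^y(x)\,dy .
\]
They are $\Gamma$-periodic. By Lemma \ref{le:orbit} and \eqref{eq:far}, for $|\alpha|\le2$,
\begin{equation}\label{eq:glue}
|\partial^\alpha(\varphi^\sharp-\varphi^z)(x)|+|(\beta^\sharp-\beta^z)(x)|\le C'\kappa\,\tilde D(z)\,(1+|x-z|)^8 .
\end{equation}
Here $\tilde D(z):=\int(D(y)+D(z))(1+|y-z|)^{-4}\,dy$, which satisfies $\av{\tilde D^2}\le C\av{D^2}$.

The essential point about $\cL$ is that it produces no error of first order in $D$.

\begin{lemma}[Cancellation of the linear terms]\label{le:noether}
With $Z:=(u,\varphi^\sharp,\beta^\sharp)$, we have
\[
\av{\cL[Z]}\ge\av{F_{j(\cdot)}}-C'\kappa\,\av{D^2+\Pi(u)} .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: The Current of a Reference.} For $T=\Delta$ put $J_T(a,f):=a\nabla f-f\nabla a$. For convolution $T$ with an even kernel $k$ put
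\[
J_T(a,f)(x):=\int k(h)\,h\int_0^1a(x-sh)\,f(x+(1-s)h)\,ds\,dh .
\]
In both cases $a\,Tf-f\,Ta=\dv J_T(a,f)$.

Let $Z_*=(V,\varphi,\beta)\in\cM$ and $\bar\varrho=\varrho(V)-m$. The three equations \eqref{eq:EL} say that the derivative of $\cL$ at $Z_*$ in a direction $\zeta=(\dot u,\dot\varphi,\dot\beta)$ is a divergence:
\begin{gather*}
\cL'[\zeta]=\dv\Theta[\zeta],\\
\Theta[\zeta]:=J_\Delta(\varphi-2V,\dot\varphi)+2\delta J_K(\bar\varrho,\dot\beta)+J_{\tilde w}\big(\bar\varrho,\varrho'(V)\dot u\big).
\end{gather*}
We claim that, for every infinitesimal motion $\xi$,
\begin{equation}\label{eq:gap}
\text{the spectrum of }\Theta[\xi\cdot\nabla Z_*]\text{ is disjoint from }\overline{B_{1/2}} .
\end{equation}

The fields $\Theta[\partial_iZ_*]$ and $S_{il}:=\Theta[x_l\partial_iZ_*]-x_l\Theta[\partial_iZ_*]$ have the periodicity of $Z_*$, and
\[
\Theta[\xi\cdot\nabla Z_*]=\sum_i\xi_i\,\Theta[\partial_iZ_*]+\sum_{i,l}\partial_l\xi_i\,S_{il}.
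\]
All non-zero frequencies of $Z_*$ have length at least $t_j>1/2$. So it suffices to show that these periodic fields have mean zero. The field $S_{il}$ is odd about a center of inversion of $Z_*$, so its mean vanishes.

For the other field, let $A_sx:=x+sx_le_i$. The function $\cL[Z_*(A_s\,\cdot)](A_s^{-1}x)$ has the periodicity of $Z_*$. Its derivative at $s=0$ is
\[
\cL'[x_l\partial_iZ_*]-x_l\,\cL'[\partial_iZ_*]=\Theta[\partial_iZ_*]\cdot e_l+\dv S_{il}.
\]
By \eqref{eq:dual} and \eqref{eq:EL}, its mean equals $\F[V(A_s\,\cdot)]+O(s^2)$. Proposition \ref{pr:phases}(c) thus gives $\av{\Theta[\partial_iZ_*]}=0$, and \eqref{eq:gap} follows.

\textit{Step 2: Localization.} Write $\chi_z:=\chi(\cdot-z)$, let $\av\cdot_z$ denote the mean in $z$, and let $\Theta_z$ be the current of $Z^z$. We expand
\[
\av{\cL[Z]}=\Av{\int\chi_z\,\cL[Z]\,dx}_z
\]
about $Z^z$. Since $\hat\chi$ vanishes at all non-zero frequencies of $Z^z$, the term of order zero is exactly $\av{F_{j(\cdot)}}$.

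In the error terms below, each difference of fields is controlled by the definition of $D$, by Lemma \ref{le:orbit} together with \eqref{eq:far}, or by \eqref{eq:glue}. These bounds involve fixed powers of the distances between the points concerned. The powers are absorbed by the decay of $\chi$ and $K$ and by the moments of $\tilde w$, which is why $N$ must be large. Moreover, every term of $\cL$ and of $\Theta$ contains a factor of size $\kappa$.

We have
\[
|G(u)-G(V^z)-G'(V^z)(u-V^z)|\le C\kappa\big(|u-V^z|^2+|u-V^z|^4\big),
\]
and the other terms of $\cL$ are polynomial. By \eqref{eq:quartic}, the terms of order at least two therefore contribute at most $C'\kappa\av{D^2+\Pi(u)}$ in absolute value.

\textit{Step 3: The Linear Term.} We integrate by parts and insert $1=\int\chi_y\,dy$. The linear term becomes
\[
-\Av{\iint\chi_y\,\nabla\chi_z\cdot\Theta_z[Z-Z^z]\,dx\,dy}_z .
\]
The $x$-integral is invariant under simultaneous translations of $y$ and $z$ by $\Gamma$. We may therefore average over $y$ and integrate over $z$ instead. Replacing $\Theta_z$ by $\Theta_y$ creates a product of two differences, and hence an error of at most $C'\kappa\av{D^2}$. Now write
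\[
Z-Z^z=(Z-Z^y)-(Z^z-Z^y).
\]
The first part contributes nothing, because $\int\nabla\chi_z\,dz=0$. By Lemma \ref{le:orbit}, we may replace $Z^z-Z^y$ by $\xi_{yz}\cdot\nabla Z^y$ for an infinitesimal motion $\xi_{yz}$, again with an error of at most $C'\kappa\av{D^2}$. Finally, the spectrum of $\chi_y\nabla\chi_z$ lies in $\overline{B_{1/2}}$. So \eqref{eq:gap} gives
\[
\int\chi_y\,\nabla\chi_z\cdot\Theta_y[\xi_{yz}\cdot\nabla Z^y]\,dx=0
\]
for all $y$ and $z$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lower}]
Apply Lemma \ref{le:local} with $\gamma=1/(2C_1)$, and fix $\eps$ with $|\eps|\le\eps_0$. Put
\[
X:=\nabla(u-\phi-\varphi^\sharp),\qquad Y:=\delta K*\bar\varrho-\beta^\sharp .
\]
The first two equations in \eqref{eq:EL} give, for every $z$,
\begin{align*}
\Delta(u-V^z)+\varrho(u)-\varrho(V^z)&=\dv X^z,\qquad X^z:=X+\nabla(\varphi^\sharp-\varphi^z),\\
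\delta K*\big(\varrho(u)-\varrho(V^z)\big)&=Y+\beta^\sharp-\beta^z .
\end{align*}
We combine these by means of $K=(\Delta+1)K_1$ and the identity
\[
\frac\eps2\Delta q(u)=(\Delta+1)\varrho(u)-\big(\Delta u+\varrho(u)\big).
\]
The result is
\[
\Delta K_1*\big(q(u)-q(V^z)\big)=Y^z:=\frac2\eps\Big(\frac{Y+\beta^\sharp-\beta^z}{\delta}-K_1*\dv X^z\Big).
\]
Thus \eqref{eq:res} holds with $X^z$ and $Y^z$. We average \eqref{eq:local} over $z$ and use $\av\cN=0$, \eqref{eq:glue} and \eqref{eq:Dd}. This yields
\[
\av{d^2}\le\Big(\frac12+C'\kappa^2\Big)\av{d^2}+C'\av{|X|^2+Y^2+\Pi(u)} .
\]
For small $\kappa$ we conclude that $\av{d^2}\le C'\av{|X|^2+Y^2+\Pi(u)}$. By \eqref{eq:dual}, Lemma \ref{le:noether} and \eqref{eq:Dd},
\[
\F[u]\ge\av{F_{j(\cdot)}}+(1-C'\kappa)\av{|X|^2+Y^2+\Pi(u)} .
\]
The last two inequalities prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} (ii)]
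We take $\eta$ so small that Proposition \ref{pr:lower} applies throughout $\mathcal O$ and $[\vartheta_-,\vartheta_+]$. If the index $j(z)$ is optimal, then $\dist(z)=|\eps|\,d(z)$. Otherwise $\dist(z)^2\le C(1+d(z)^2)$, while $F_{j(z)}-\min_jF_j$ is bounded below by a positive constant. So \eqref{eq:main} follows from the proposition.

If $\E_\vartheta[\rho]=e(\vartheta)$, then the continuous function $\dist$ vanishes identically. On each unit ball, $u$ then agrees with an optimal reference. By Lemma \ref{le:orbit}, these references all coincide. The converse is clear.
\end{proof}

\begin{appendices}

\section{Appendix: Bounded solutions of the limit equations}\label{ap:nonlinear}

Let $f$ be a tempered distribution with spectrum in $\overline{B_2}$. By the choice of $b_1$, the equation $\Delta K_1*f=0$ implies
\begin{equation}\label{eq:poly}
\Delta(\Delta+2)(\Delta+3)(\Delta+4)f=0 .
\end{equation}
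In particular, $|k|^2\in\{0,2,3,4\}$ on the spectrum of $f$. This applies to $f=q(u)$ in \eqref{eq:limit} and to $f=(V-2)v$ in \eqref{eq:linear}.

\begin{proposition}\label{pr:liouville}
Every bounded real solution of \eqref{eq:limit} is of the form $u_j\circ g$, with $j\in\{0,2,3\}$ and a rigid motion $g$.
\end{proposition}

\begin{proof}
Assume $u\ne0$. The spectrum $S$ of $u$ is a compact subset of the unit sphere with $S=-S$. Let $H(\xi):=\max_{k\in S}k\cdot\xi$. By \eqref{eq:poly}, the bounded function
\[
\Phi:=\nabla u\cdot\nabla u+u^2=\tfrac12(\Delta+4)u^2
\]
has its spectrum in $\{|k|\le\sqrt3\}$. By the Paley--Wiener and Phragm\'en--Lindel\"of theorems, $u$ and $\Phi$ extend to entire functions with
\begin{equation}\label{eq:PW}
|u(x+i\xi)|\le Ce^{H(\xi)},\qquad|\Phi(x+i\xi)|\le Ce^{\sqrt3|\xi|}.
\end{equation}
In directions where $2H(\xi)>\sqrt3|\xi|$, the function $\log u$ is thus almost harmonic and almost solves an eikonal equation. We use this to show that $S$ is finite.

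\textit{Step 1: The First Bound in \eqref{eq:PW} Is Sharp.} Fix $\xi$ and $c>0$. We claim that
\begin{equation}\label{eq:sharp}
\liminf_{t\to\infty}\ \sup_{|x|\le e^{ct/2}}t^{-1}\log|u(x+it\xi)|\ge H(\xi).
\end{equation}
Choose $k_0\in S$ with $k_0\cdot\xi=-H(\xi)$. Choose a test function $\psi$, supported in $B_\nu(k_0)$, on which $\hat u$ does not vanish. The value of $\hat u$ on $\psi$ equals $\int u(x+it\xi)\psi_t(x)\,dx$, where $\psi_t$ is the Fourier transform of $e^{tk\cdot\xi}\psi$. For every $n$ and $t\ge1$,
\[
|\psi_t(x)|\le C_n\,t^n\,e^{-t(H(\xi)-\nu|\xi|)}(1+|x|)^{-n}.
\]
For large $n$, the region $|x|>e^{ct/2}$ contributes $o(1)$ to the integral, by \eqref{eq:PW}. The remaining region must therefore give a contribution bounded away from zero. Since $\nu>0$ is arbitrary, \eqref{eq:sharp} follows.

\textit{Step 2: Separation of the Spectrum.} We show that $H$ is harmonic in the open cone $\mathcal C:=\{2H(\xi)>\sqrt3|\xi|\}$. Each point of $\mathcal C$ has a neighborhood $\mathcal U$ on which
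\[
\tfrac{\sqrt3}2|\xi|+2c<\alpha_1<\alpha_2<H(\xi)
\]
for suitable constants $c>0$, $\alpha_1$, $\alpha_2$. Let $\Psi$ be a smooth convex function that is constant on $(-\infty,\alpha_1]$ and equals the identity on $[\alpha_2,\infty)$. For $\xi\in\mathcal U$ put
\[
\ell(x,\xi):=t^{-1}\log|u(x+it\xi)| .
\]
Then $\Psi(\ell)$ is smooth, bounded below, and at most $H(\xi)+O(1/t)$.

Where $\ell>\alpha_1$, the function $\theta:=\Phi/u^2$ is $O(e^{-4ct})$. There the holomorphic gradient $\zeta:=\nabla u/u$ satisfies
\[
\zeta\cdot\zeta=-1+\theta,\qquad\dv\zeta=-\theta .
\]
Consequently $\nabla_x\ell=t^{-1}\re\zeta$, $\nabla_\xi\ell=-\im\zeta$, $\Delta_x\ell=-t^{-1}\re\theta$ and $\Delta_\xi\ell=t\re\theta$. On all of $\R^3\times\mathcal U$ we obtain
\begin{equation}\label{eq:sub}
\Delta_x\Psi(\ell)\ge-Ce^{-4ct},\qquad(\Delta_\xi-t^2\Delta_x)\Psi(\ell)=\Psi''(\ell)+O(te^{-4ct}).
\end{equation}

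Let $\mu_t$ be the dilate, by the factor $e^{ct}$, of a fixed smooth radial probability density with compact support. Put
\[
M_t(\xi):=\int\Psi(\ell(x,\xi))\,\mu_t(x)\,dx .
\]
By \eqref{eq:sharp}, there is $x_t$ with $|x_t|\le e^{ct/2}$ and $\Psi(\ell(x_t,\xi))\ge H(\xi)-o(1)$. The first relation in \eqref{eq:sub} gives the sub-mean value inequality for $\mu_t(\cdot-x_t)$, with an error $O(e^{-2ct})$. Shifting the center back to the origin costs $O(e^{-ct/2})$. Hence $M_t(\xi)\to H(\xi)$.

Since $\Psi(\ell)\le H(\xi)+o(1)$, it follows that the $\mu_t$-measure of $\{\ell\le\alpha_2\}$ tends to zero. Thus $\int\Psi''(\ell)\mu_t\,dx\to0$. Integration by parts gives $t^2\int\mu_t\,\Delta_x\Psi(\ell)\,dx=O(t^2e^{-2ct})$. By the second relation in \eqref{eq:sub}, $\Delta M_t\to0$. All these limits hold pointwise and boundedly in $\mathcal U$, so $\Delta H=0$ there.

A convex harmonic function is affine, so $\nabla H$ is constant on each component of $\mathcal C$. If $k,k'\in S$ make an angle smaller than $60^\circ$, the segment between them lies in $\mathcal C$, and $k=\nabla H(k)=\nabla H(k')=k'$. Therefore
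\begin{equation}\label{eq:sep}
|k-k'|\ge1\qquad\text{for all distinct }k,k'\in S .
\end{equation}
In particular $S$ is finite. Being bounded, $u$ is a sum $\sum_{k\in S}a_ke^{ik\cdot x}$ with constant coefficients.

\textit{Step 3: The Spectrum Is Part of a Root System.} Suppose that $k,k'\in S$ and $0<k\cdot k'<1/2$. Then $2<|k+k'|^2<3$, so the coefficient of $u^2$ at $k+k'$ vanishes. Hence $k+k'=l+l'$ for another pair $l,l'\in S$. The point $l$ lies on the circle with diameter $[k,k']$, so
\[
|l-k|^2+|l-k'|^2=|k-k'|^2<2 .
\]
This contradicts \eqref{eq:sep}. As $S=-S$, we conclude that $2k\cdot k'\in\Z$ for all $k,k'\in S$.

By Witt's theorem, an integral lattice generated by vectors of squared length $2$ is an orthogonal sum of root lattices of types $A$, $D$, $E$ \cite[Chapter 4]{CS}. In rank at most three, only $A_1$, $A_2$ and $A_3$ can occur. Since $q(u)$ has no spectrum on the unit sphere,
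\begin{equation}\label{eq:reson}
\sum_{l+l'=k}a_la_{l'}=4a_k\qquad\text{for }|k|=1 .
\end{equation}
So each element of $S$ is a sum of two elements of $S$, which excludes summands $A_1$. After a rotation, $S\subset R_3$.

\textit{Step 4: The Amplitudes.} Let $A$ be the Hermitian $4\times4$ matrix with zero diagonal and with $A_{il}=a_{(e_i-e_l)/\sqrt2}$. Equation \eqref{eq:reson} says that $A^2-2A$ is diagonal. This matrix commutes with $A$, so it is scalar on each irreducible block of $A$.

A non-zero irreducible block, of size $n$, therefore has only the eigenvalues $1\pm\mu$, with $\mu>0$. Both occur, because the trace is zero, and for the same reason $1+\mu$ has the smaller multiplicity. As $n\le4$, the eigenvalue $1+\mu$ is simple, $n\in\{3,4\}$ and $\mu=n/(n-2)$. There is room for only one such block.

The block equals $1-\mu$ plus $2\mu$ times a rank one projection, and its diagonal is zero. Its off-diagonal entries are therefore
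\[
A_{il}=\frac2{n-2}\,e^{i(\theta_i-\theta_l)} .
\]
A translation removes the phases. This gives $u_2$ for $n=3$ and $u_3$ for $n=4$.
\end{proof}

\section{Appendix: The linearized equations}\label{ap:linear}

\begin{proposition}\label{pr:linear}
Let $V$ be a translate of $u_j$, and let $v$ be a real tempered solution of \eqref{eq:linear}. Then $v=(\xi+\sigma x_3x^\perp)\cdot\nabla V$, where $\xi$ is an infinitesimal motion, $\sigma\in\R$, and $\sigma=0$ unless $j=2$.
\end{proposition}

\begin{proof}
The asserted class of vector fields is invariant under translations, once we discard multiples of $e_3$ for $j=2$. So we may assume $V=u_j$. The spectrum $S$ of $v$ lies on the unit sphere. If $j=0$, then \eqref{eq:poly} gives $v=0$.

Let $j\in\{2,3\}$, $R:=R_j$ and $a:=2/(j-1)$. By \eqref{eq:poly},
\begin{equation}\label{eq:T}
a\sum_{r\in R}\hat v(\cdot-r)=2\hat v\qquad\text{on the set }\{k:|k|^2\notin\{0,2,3,4\}\}.
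\end{equation}

\textit{Step 1: The Spectrum Lies in $R$.} Suppose that $k\in S\setminus R$ and $r\in R$ satisfy $|k-r|^2<2$ and $|k-r|\ne1$. Then $|k+r|^2\in(2,3)\cup(3,4)$. By \eqref{eq:T} near $k+r$, we must have $k+r=k'+r'$ with $k'\in S$ and $r'\in R\setminus\{r\}$. The point $r'$ lies on the circle with diameter $[k,r]$, so
\[
0<|k-r'|^2=|k-r|^2-|r-r'|^2\le|k-r|^2-1 .
\]
This is impossible if $|k-r|<1$, so $k$ has distance at least $1$ from $R$. It is then also impossible if $1<|k-r|^2<2$. Hence $k\cdot r\in\{0,\pm1/2\}$ for all $k\in S\setminus R$ and $r\in R$.

For $j=3$ there is no such $k$, because every unit vector is within $45^\circ$ of $R_3$. For $j=2$ there are finitely many candidates, of two kinds.
\begin{itemize}
\item The poles $\pm e_3$. No point $\pm e_3-r$ is a unit vector, so \eqref{eq:T} gives $\hat v=0$ near them.
\item Triples $k_1,k_2,k_3$ that form a regular tetrahedron with the origin and whose differences lie in $R_2$. Near the origin, the distributions $T_i:=\hat v(k_i+\cdot)$ satisfy $T_l+T_n=T_i$ whenever $\{i,l,n\}=\{1,2,3\}$. So they all vanish.
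\end{itemize}
Thus $S\subset R$, and $v=\sum_{r\in R}p_r(x)e^{ir\cdot x}$ with polynomials satisfying $p_{-r}=\overline{p_r}$.

\textit{Step 2: The Polynomials.} Write $p_{il}:=p_{(e_i-e_l)/\sqrt2}$, $s_i:=\sum_{l\ne i}p_{il}$ and $n:=j+1$. Near the points of $R$, equation \eqref{eq:T} reads
\[
\sum_{k\ne i,l}(p_{ik}+p_{kl})=(n-2)\,p_{il},\qquad\text{that is,}\qquad n\,p_{il}=s_i+\overline{s_l}.
\]
Summing over $l\neq i$ gives $2\re s_i=\sum_l\overline{s_l}$. Summing this over $i$ and using $n\ne2$, we see that all $s_i$ are purely imaginary. Hence $p_r=ia\,r\cdot y$ for a real polynomial vector field $y$ with values in the span of $R$. In other words, $v=y\cdot\nabla V$.

The real and imaginary parts of $(\Delta+1)(p_re^{ir\cdot x})=0$ are
\[
r\cdot(\nabla y)\,r=0,\qquad r\cdot\Delta y=0\qquad(r\in R).
\]
The matrices $r\otimes r$ span the symmetric matrices on the span of $R$. For $j=3$, the field $y$ is therefore an infinitesimal motion. For $j=2$ we get $y=y_0(x_3)+\alpha(x_3)x^\perp$, and $\Delta y=0$ makes $y_0$ and $\alpha$ affine. The field $y_0(x_3)+\alpha(0)x^\perp$ is the horizontal part of an infinitesimal motion, and $\partial_3V=0$. This proves the claim, with $\sigma=\alpha'$.
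\end{proof}

\end{appendices}

\end{document}
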